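\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ta}{\tilde\alpha}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}

\title{Poisson pair correlation in the spectrum\\ of every strictly convex billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The eigenvalues of the Friedlander model are the values of a symbol on a lattice. In a general smooth strictly convex plane domain this remains true, approximately, of the Dirichlet eigenvalues attached to Lazutkin's caustics near the boundary, which form a positive fraction of the spectrum. We prove that for every such domain these eigenvalues have Poisson pair correlation, as predicted by Berry, Tabor and Robnik. No integrability, analyticity or genericity is assumed. It follows that the pair correlation of the full spectrum never shows level repulsion. For domains close to a disk the result covers all but an arbitrarily small fraction of the spectrum.
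\end{abstract}

\section*{Introduction}

Call a bounded convex plane domain $\Omega$ an {\em oval} if its boundary is $C^\infty$ and has positive curvature. Write $\lambda_1<\lambda_2\le\cdots$ for the Dirichlet eigenvalues of $\Delta=-\partial_1^2-\partial_2^2$ on $\Omega$, and $Z(t)=\sum e^{it\sqrt{\lambda_j}}$ for the wave trace. On bounded time intervals the singularities of $Z$ come from closed billiard trajectories and gliding rays \cite{AM}. Colin de Verdi\`ere, Guillemin and Jerison \cite{CGJ} analyzed the effect of the gliding ray for Friedlander's model operator. They used the fact that its eigenvalues
\begin{equation}\label{friedl}
n^2+n^{4/3}t_m,\qquad {\rm Ai}(-t_m)=0,
\end{equation}
are the values of a symbol on a lattice, given to leading order by the Bohr--Sommerfeld rule.

The numbers $\sqrt{\lambda_j}$ of size $T$ have mean spacing of order $1/T$. The trace therefore resolves individual eigenvalues only at times of order $T$, far beyond the reach of the trace formula. At this scale there are two basic conjectures. Berry and Tabor \cite{BT} predicted that the spectrum of a typical integrable system has the local statistics of a Poisson process. For a system that has invariant tori but is not integrable, Berry and Robnik \cite{BR} predicted the same for the {\em regular spectrum}, the part obtained by quantizing the tori.

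The first statistic to test is the pair correlation. A sequence $\nu_i\to\infty$ with $\#\{i:\nu_i\le\Lambda\}\sim D\Lambda$, $D>0$, has {\em Poisson pair correlation} if, for all $a<b$,
\begin{equation}\label{ppc}
\#\{(i,j):\ i\ne j,\ \nu_i\le\Lambda,\ a\le\nu_i-\nu_j\le b\}\sim D^2(b-a)\Lambda\qquad(\Lambda\to\infty).
\end{equation}
Poisson laws were proved for random models by Sinai \cite{Si} and Major \cite{Maj}, and \eqref{ppc} was proved for almost every flat torus by Sarnak \cite{Sa}. For individual systems, \eqref{ppc} is due to Eskin, Margulis and Mozes \cite{EMM2} for Diophantine flat tori and to Marklof \cite{Mar} for tori with flux. See \cite{KMW,Lu} for recent examples. These individual systems are all integrable, and their eigenvalues are the values of a quadratic polynomial. We know of no earlier result for a given non-integrable system.

By Lazutkin's theorem \cite{L1}, the billiard in an oval has a Cantor family of invariant curves near the boundary. In Section \ref{sec:actions} we attach to such a family a set $\cR\subset\Z^2-(\frac14,0)$ of quantum numbers, a Hamiltonian $F$ in action variables, and the fraction $\rho>0$ of phase space that the family and its time reversal occupy. We call the family {\em admissible} if it satisfies three explicit differential inequalities.

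\begin{theo}\label{main}
Let $\Omega$ be any oval.

\noindent
a) Lazutkin's invariant curves near $\partial\Omega$ form admissible families. Given $\e>0$, every oval sufficiently close to a disk in $C^\infty$ has an admissible family with $\rho>1-\e$.

\noindent
b) For an admissible family there is a smooth function $h$, homogeneous of degree $0$, with the following property. To all but finitely many $x\in\cR$ one can assign two Dirichlet eigenvalues
\[
\nu_x,\ \nu_x'=F(x)^2+h(x)+O(|x|^{-1/6}),
\]
no eigenvalue being used more often than its multiplicity. These doublets make up the fraction $\rho$ of the spectrum.

\noindent
c) The sequence $(\nu_x)_{x\in\cR}$ has Poisson pair correlation.
\end{theo}

Part (c) is the main assertion. It has a consequence that does not mention caustics.

\begin{cor}\label{cor}
For every oval there is $\rho>0$ such that, for all $a<b$,
\[
\liminf_{N\to\infty}\frac1N\,\#\Big\{(i,j):\ i\le N,\ j\neq i,\ a\le\frac{|\Omega|}{4\pi}(\lambda_i-\lambda_j)\le b\Big\}\ \ge\ \rho^2(b-a).
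\]
In particular the differences $\lambda_i-\lambda_j$ are dense in $\R$. One can take $\rho\to1$ as $\Omega$ tends to a disk.
\end{cor}

The doublets themselves contribute an atom at the origin, as Shnirelman observed (see his addendum to \cite{L2}). The corollary applies also to intervals that avoid the origin, so there is no level repulsion even when this atom is ignored. We prove nothing about higher correlations, the distribution of consecutive gaps, or the irregular part of the spectrum.

A pair counted in \eqref{ppc} is a rational point of height $T=\sqrt\Lambda$ within $O(T^{-2})$ of a surface in projective $3$-space. This is exactly the distance at which Huang's asymptotic formula \cite{Hu} stops, and at which it fails for rational quadrics. Smith \cite{Sm} recently obtained lower bounds at this distance for hypersurfaces other than rational quadrics. We need an asymptotic formula, and we need it over a Cantor set. The geometric fact that makes this possible is that the curve $F=1$ of every oval ends in the same semicubical cusp as that of the model \eqref{friedl}. Near the cusp it is nowhere a conic, and no two of its arcs are linearly equivalent. The first property gives equidistribution of an associated family of lattices in $\R^4$. The second controls their excursions to infinity.

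The passage from points near a submanifold to unipotent flows goes back to Elkies and McMullen \cite{E,EM}, and the linear algebra of Section \ref{sec:equi} is in the spirit of Shah \cite{Sh2}. The functions $\alpha_k$ of Section \ref{sec:cusp}, and the role of nearly isotropic planes, come from \cite{EMM1,EMM2}. Kim \cite{Ki} used avoidance estimates to bound moments of order greater than one for ternary forms. Quasimodes on Cantor families of tori are due to Lazutkin and Colin de Verdi\`ere \cite{L2,CdV} (see also \cite{PT}). We include a short construction with the accuracy that we need.

Section \ref{sec:actions} introduces the action variables and proves part (a), and Section \ref{sec:quasi} proves part (b). Sections \ref{sec:equi} and \ref{sec:cusp} contain the equidistribution theorem and the moment bound, which are combined in Section \ref{sec:count} to prove part (c). In Section \ref{sec:friedl} we return to the Friedlander model and the wave trace. The theorems that we quote are stated in the Appendix as (A1)--(A5). The letters $c,C$ denote positive constants that may change from line to line.

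\section{Invariant curves and action variables}\label{sec:actions}

\begin{defi}\label{family}
A {\em family of invariant curves} consists of a compact interval $J\subset(0,\frac12)$, a compact set $K\subset{\rm int}\,J$ of positive measure without isolated points, and a smooth map $X:\R/\Z\times J\to\partial\Omega$, with these properties.

\noindent
i) Each $X(\cdot,\om)$ is a positively oriented diffeomorphism. The chord from $X(\theta,\om)$ to $X(\theta+\om,\om)$ makes an acute angle with the oriented boundary at both ends. The map sending $(\theta,\om)$ to the pair of endpoints is an immersion.

\noindent
ii) For $\om\in K$ the points $X(\theta+j\om,\om)$, $j\in\Z$, are the successive vertices of a billiard trajectory.

\noindent
iii) There is $c>0$ with $|m+n\om|\ge cn^{-2}$ for all $\om\in K$, $m\in\Z$, $n\in\Z\setminus\{0\}$.
\end{defi}

Let
\[
\beta(\om)=\int_0^1|X(\theta+\om,\om)-X(\theta,\om)|\,d\theta
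\]
be the mean length of the chords. The family is {\em admissible} if, on $J$,
\begin{equation}\label{admissible}
\beta''<0,\qquad \kappa:=\tfrac12\sqrt{-\beta/\beta''}\,\big(\log(-\beta^3\beta'')\big)'>0,\qquad\kappa'<0 .
\end{equation}

The {\em action curve} is
\[
\gamma(\om)=\frac1{2\pi}(\beta-\om\beta',\ \beta').
\]
Differentiation gives
\[
\gamma'=\frac{\beta''}{2\pi}(-\om,1),\qquad \gamma\wedge\gamma'=\frac{\beta\beta''}{4\pi^2},\qquad
\gamma''=-\frac{\beta''}{\beta}\gamma+\Big(\frac{\beta'''}{\beta''}+\frac{\beta'}{\beta}\Big)\gamma' .
\]
In the parameter $\sigma$ defined by $d\sigma=\sqrt{-\beta''/\beta}\,d\om$, an admissible family therefore has
\begin{equation}\label{arc}
\mu:=|\gamma\wedge\dot\gamma|>0,\qquad\ddot\gamma=\gamma+\kappa\dot\gamma,\qquad\kappa>0,\qquad\dot\kappa<0 .
\end{equation}
Thus $\kappa$ is the centro-affine curvature of $\gamma$. It is invariant under linear maps and vanishes on conics centered at the origin.

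Concavity of $\beta$ gives $2\pi\gamma(\om)\cdot(1,\om_1)\ge\beta(\om_1)>0$ for $\om,\om_1\in J$. So $\gamma$ lies in a half-plane and meets each ray at most once. On the cone over $\gamma$ define $F(x)>0$ and $\om(x)$ by $x=F(x)\gamma(\om(x))$. Since $\nabla F\cdot\gamma=1$ and $\nabla F\cdot\gamma'=0$,
\begin{equation}\label{gradF}
\nabla F=\frac{2\pi}{\beta}(1,\om).
\end{equation}
Put $\cZ=\Z^2-(\frac14,0)$ and
\[
\cR=\{x\in\cZ:\ \dist(\om(x),K)\le1/F(x)\},
\]
\begin{equation}\label{density}
D=\frac12\int_K\mu\,d\sigma=\frac1{8\pi^2}\int_K\beta|\beta''|\,d\om,\qquad \rho=\frac{8\pi D}{|\Omega|}.
\end{equation}
Over $K$ the invariant area on the space of chords is $|\beta''|\,d\theta\,d\om$. This identifies $\rho$ with the fraction of phase space described in the Introduction, but only the formula \eqref{density} will be used.

\begin{proof}[Proof of Theorem \ref{main}(a)]
Any set of positive measure contains a compact subset of almost the same measure that satisfies (iii) and has no isolated points. So we need only consider (i), (ii) and \eqref{admissible}.

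Take the map $X$ of (A1), which is smooth up to $\om=0$. Let $s(\theta,\om)$ be the arclength coordinate of $X$, and let $\delta=s(\theta+\om,\om)-s(\theta,\om)$. As $\om\to0$, the angles in (i) tend to $0$ and the Jacobian tends to $s_\theta^2$. Hence (i) holds for small $\om>0$.

The chord length is smooth for $\om\ge0$ and equals $\delta-{\bf k}^2\delta^3/24+O(\delta^4)$, where ${\bf k}>0$ is the curvature of $\partial\Omega$. Since $\int_0^1\delta\,d\theta=|\partial\Omega|\,\om$, the function $\beta$ is smooth up to $0$ and
\[
\beta(\om)=|\partial\Omega|\,\om-c_1\om^3+O(\om^4),\qquad c_1>0 .
\]
Consequently $-\beta/\beta''$ and $-\beta^3\beta''/\om^4$ are smooth and positive near $0$, and
\[
\kappa(\om)=c_2/\om+(\mbox{a smooth function}),\qquad c_2>0 .
\]
So \eqref{admissible} holds on some interval $(0,\om_0)$. Every compact $J\subset(0,\om_0)$ that meets Lazutkin's set in positive measure gives admissible families.

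For the unit disk, $X=e^{2\pi i\theta}$, $\beta=2\sin\pi\om$ and $\kappa=2\cot\pi\om$. Conditions (i) and \eqref{admissible} hold on all of $(0,\frac12)$, and on $J=[\eta,\frac12-\eta]$ they survive $C^4$-small perturbations of $X$. Also $\int_0^{1/2}\beta|\beta''|\,d\om=\pi^2$, which corresponds to $\rho=1$. Take $\eta$ small and apply the second half of (A1).
\end{proof}

\section{Quasimodes}\label{sec:quasi}

Fix an admissible family. We suppress the second argument of $X$, and write $\equiv$ between smooth functions that agree for $\om\in K$. As $K$ has no isolated points, such functions agree there to infinite order.

\begin{prop}\label{quasimode}
There are a real function $h$, smooth and homogeneous of degree $0$, and for large $x\in\cR$ functions $U_x\in H^2\cap H_0^1(\Omega)$, with the following properties. Put $E(x)=F(x)^2+h(x)$.

\noindent
a) $\|(\Delta-E(x))U_x\|\le CF(x)^{-1/2}$.

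\noindent
b) Let $\cR_T=\{x\in\cR:|E(x)-T^2|\le T^{2/3}\}$. For large $T$, the Gram matrix of the functions $U_x,\overline{U_x}$, $x\in\cR_T$, is bounded below by a positive constant independent of $T$.
\end{prop}

\begin{proof}
Write $X(\theta+\om)-X(\theta)=\ell(\theta)e(\theta)$ with $|e|=1$, and let $e^\perp$ be $e$ turned through $+\pi/2$. Then
\[
\langle X_\theta(\theta),e^\perp(\theta)\rangle<0<\langle X_\theta(\theta+\om),e^\perp(\theta)\rangle,
\]
so that $e_\theta=\tau e^\perp$ with $\tau>0$. For $\om\in K$, the law of reflection says that $e(\theta)-e(\theta+\om)$ is normal to the boundary at $X(\theta+\om)$. Define
\[
S(\theta)=\int_0^\theta\langle X_\theta,e\rangle,\qquad R(\theta)=S(\theta)+\ell(\theta)-S(\theta+\om).
\]
We have
\[
\beta'=\int_0^1\langle X_\theta(\theta+\om)+X_\om(\theta+\om)-X_\om(\theta),\,e(\theta)\rangle\,d\theta .
\]
For $\om\in K$ we may replace $e(\theta)$ by $e(\theta+\om)$ in the first two terms, and the last two then cancel. Also $R_\theta=\langle X_\theta(\theta+\om),e(\theta)-e(\theta+\om)\rangle\equiv0$, and $R$ has mean $\beta-\om S(1)$. Therefore
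\begin{equation}\label{SR}
S(1)\equiv\beta',\qquad R\equiv\beta-\om\beta'.
\end{equation}

Suppose that $k\beta'(\om)\in2\pi\Z$ and $\dist(\om,K)=O(1/k)$. For $b$ in a bounded subset of $C^\infty(\R/\Z)$, put
\begin{gather*}
\Phi(Y,\theta)=\langle Y-X(\theta),e(\theta)\rangle+S(\theta),\\
u(Y)=\sqrt{\frac k{2\pi}}\int_0^1e^{ik\Phi(Y,\theta)}\,e^{ik(\beta'-S(1))\theta}\,\sqrt\tau\,\Big(1+\frac{ib}k\Big)\,d\theta .
\end{gather*}
The second exponential makes the integrand periodic. By \eqref{SR} it is $1+O(k^{-\infty})$ with all derivatives. As a superposition of plane waves, $u$ satisfies $\Delta u=k^2u$ exactly.

Since $\Phi_\theta=\tau\langle Y-X,e^\perp\rangle$, the critical points correspond to the chords whose lines pass through $Y$. At the boundary point $Y=X(\theta+\om)$ there are exactly two, $\theta+\om$ and $\theta$. The critical values are $S(\theta+\om)$ and $S(\theta+\om)+R(\theta)$. The values of $\Phi_{\theta\theta}/\tau$ at these points are
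\[
-\langle X_\theta(\theta+\om),e^\perp(\theta+\om)\rangle>0\quad\mbox{and}\quad-\langle X_\theta(\theta+\om),e^\perp(\theta)\rangle<0,
\]
and their sum is $\equiv0$. By stationary phase \cite[Theorem 7.7.5]{H}, $u(X(\theta+\om))$ is a bounded multiple of
\begin{equation}\label{bdry}
1+\frac ik\big(b(\theta+\om)+f_+\big)+e^{i(kR-\pi/2)}\Big(1+\frac ik\big(b(\theta)+f_-\big)\Big)+O(k^{-2}).
\end{equation}
Here $f_\pm(\theta,\om)$ are smooth and independent of $b$ and $k$. They are real, because for a real phase and a real amplitude the first correction in the stationary phase expansion is imaginary.

Let $r(\om)=\int_0^1(f_+-f_-)\,d\theta$. Given a large $x=(m-\frac14,n)\in\cR$, define $k=k_x$ and $\om=\om_x$ by
\[
k\gamma(\om)=x+\frac{r(\om(x))}{2\pi F(x)}\,(1,0).
\]
Then $k\beta'=2\pi n$ and $\om=\om(x)+O(k^{-2})$. By \eqref{SR},
\[
e^{i(kR-\pi/2)}=-1-ir(\om)/k+O(k^{-2}).
\]
By \eqref{gradF}, $k^2=E(x)+O(k^{-2})$ if we set $h(x)=(2r/\beta)(\om(x))$.

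Choose $\om_*\in K$ within $O(1/k)$ of $\om$, and solve
\[
b(\theta+\om_*)-b(\theta)=r(\om_*)-(f_+-f_-)(\theta,\om_*)
\]
by Fourier series. Condition (iii) bounds the solution of mean zero in $C^\infty$, uniformly in $\om_*$. With this $b$, the expression \eqref{bdry} is $O(k^{-2})$.

Let $v$ solve $(\Delta+k^2)v=0$ in $\Omega$, with $v=u$ on $\partial\Omega$. The maximum principle gives $|v|\le Ck^{-2}$. The mean value formula improves this to
\[
|v(Y)|\le Ck^{-2}/I_0(k\dist(Y,\partial\Omega)),
\]
where $I_0$ is the modified Bessel function. So $\|v\|\le Ck^{-5/2}$. The function $U_x=u-v$ satisfies $(\Delta-k^2)U_x=2k^2v$, and (a) follows.

For (b) we first show that distinct points $x,y\in\cR_T$ satisfy
\begin{equation}\label{separation}
T|\om_x-\om_y|\ge cT^{1/6}.
\end{equation}
As $F(x)-F(y)=O(T^{-1/3})$, it is enough to show that $|x-y|\ge cT^{1/6}$. Suppose that $x-y=(m,n)$ has length at most $T^{1/6}$. Taylor's formula and \eqref{gradF} give $|m+n\om_*|\le CT^{-1/3}$. Hence $n\ne0$, and (iii) gives $|n|\ge cT^{1/6}$.

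Now fix a boundary point $Y_0$. Near $Y_0$, stationary phase gives
\[
u=A_+e^{ik\psi_+(Y,\om)}+A_-e^{ik\psi_-(Y,\om)},
\]
where the amplitudes are bounded in $C^\infty$ and $|A_\pm|\ge c$. The vectors $\nabla\psi_\pm$ are the directions of the two chords through $Y$. By (i), at $Y_0$ the four unit vectors $\pm\nabla\psi_+$, $\pm\nabla\psi_-$ lie in the four different open quadrants bounded by the tangent and the normal, and each turns with nonzero speed as $\om$ varies. Both properties persist on a small closed disk $B\subset\Omega$ near $Y_0$.

Choose $0\ne\chi\in C_c^\infty(B)$ with $0\le\chi\le1$. On $B$ the function $v$ is exponentially small. By \eqref{separation} and integration by parts, any two of the waves occurring in the functions $U_x,\overline{U_x}$, $x\in\cR_T$, have inner product $O(T^{-\infty})$ in $L^2(\chi\,dY)$. There are $O(T^2)$ waves, and each has norm at least $c$. This proves (b).
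\end{proof}

\begin{prop}\label{doublets}
To all but finitely many $x\in\cR$ one can assign two eigenvalues in the interval $I_x=\{\lambda:|\lambda-E(x)|\le C_0F(x)^{-1/6}\}$, no eigenvalue being used more often than its multiplicity.
\end{prop}

\begin{proof}
By van der Corput's bound in (A5), $\#\cR_T=O(T^{2/3})$. Let $A\subset\cR_T$, and let $\Pi$ be the spectral projection of $\Delta$ onto $\bigcup_{x\in A}I_x$. Proposition \ref{quasimode}(a) gives $\|(1-\Pi)U_x\|\le CC_0^{-1}T^{-1/3}$ for $x\in A$, and the same holds for $\overline{U_x}$. If $C_0$ is large, Cauchy--Schwarz and Proposition \ref{quasimode}(b) show that $\Pi$ is injective on the span of these $2\#A$ independent functions. So $\bigcup_{x\in A}I_x$ contains at least $2\#A$ eigenvalues.

The intervals $I_x$, $x\in\cR_T$, have total length $O(T^{1/2})=o(T^{2/3})$. A connected union of intervals $I_x$ that contains $T^2$ therefore involves only points of $\cR_T$. Splitting into connected components, we obtain the bound $2\#A$ for every finite set $A$ of large points of $\cR$. Each $I_x$ contains finitely many eigenvalues, so Hall's marriage theorem gives the assignment.
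\end{proof}

This proves Theorem \ref{main}(b), except for the density, which is computed in Section \ref{sec:count}.

\section{Equidistribution of expanding frames}\label{sec:equi}

From here through Theorem \ref{pairs}, $\gamma:I\to\R^2$ is any smooth compact arc that satisfies \eqref{arc} and meets each ray at most once. We extend it slightly beyond $I$.

For $z=(\sigma_1,\sigma_2)\in I^2$ and $v=(x_1,x_2)\in\R^2\times\R^2$, write $x_i=a_i\gamma(\sigma_i)+b_i\dot\gamma(\sigma_i)$ and set
\[
\cF(z)v=(p,b_1,b_2,q),\qquad p=a_1-a_2,\quad q=\tfrac12(a_1+a_2).
\]
Order the coordinates of $v$ so that $\det\cF>0$. Then
\[
M(z)=\big(\mu(\sigma_1)\mu(\sigma_2)\big)^{1/4}\cF(z)\in G:=SL_4(\R).
\]
Let $g_T={\rm diag}(T,1,1,T^{-1})$. In a finite dimensional representation of $G$, a vector has {\em weight} $j\in\Z$ if $g_T$ multiplies it by $T^j$. We write $w_j$ for the component of $w$ of weight $j$, and $\pi_+$, $\pi_{\ge0}$ for the projections onto the positive and the nonnegative weights. Norms are chosen so that the weight spaces are orthogonal.

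By \eqref{arc}, $\dot a_i=-b_i$, $\dot b_i=-a_i-\kappa b_i$ and $\dot\mu=\kappa\mu$. This means that
\begin{equation}\label{ode}
\partial_iM=\big(N_i-\kappa(\sigma_i)B_i+N_i^-\big)M,\qquad i=1,2.
\end{equation}
Here
\[
N_1(p,b_1,b_2,q)=(-b_1,-q,0,0),\qquad N_2(p,b_1,b_2,q)=(b_2,0,-q,0)
\]
commute and raise weights by one. The matrix $B_i$ is the projection onto the $b_i$ axis minus $\frac14{\rm Id}$, and it preserves weights. The constant matrix $N_i^-$ lowers weights by one. It follows that $r\mapsto g_TM(z+r/T)$ solves a linear system with coefficients
\begin{equation}\label{rescaled}
N_i-T^{-1}\kappa B_i+T^{-2}N_i^- .
\end{equation}
Hence, for bounded $r\in\R^2$ and with all $r$-derivatives,
\begin{equation}\label{local}
g_TM(z+r/T)=\big(\exp(r\cdot N)+O(1/T)\big)\,g_TM(z).
\end{equation}

Let $Q=2pq-b_1^2+b_2^2$ and $H=SO(Q)^\circ$, with Lie algebra $\mathfrak h\cong\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. The matrices $N_1\pm N_2\in\mathfrak h$ have square zero and are the raising operators of the two factors, and $g_T$ is a product of diagonal elements of the two factors. Put $U=\exp(\R N_1+\R N_2)$. By highest weight theory, a $U$-fixed vector of weight $\le0$ is fixed by $H$, and so has weight $0$ if it is nonzero.

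The next lemma is where we use the fact that $\gamma$ is not a conic. {\em Flat} means vanishing to infinite order.

\begin{lem}\label{notflat}
Let $V$ be a representation of $G$ without nonzero fixed vectors. If $0\ne v\in V$, then $\pi_+M(z)v$ is not flat at any point $z_0\in I^2$. Consequently there is an integer $l\geq1$ such that
\begin{equation}\label{finitetype}
\sup_{|z-z_0|\le r}|\pi_+M(z)v|\ge cr^l|v|
\end{equation}
for all $v\in V$, all $z_0\in I^2$ and all small $r$.
\end{lem}

\begin{proof}
Let $w(z)=M(z)v$, and let $j$ be the largest weight for which $w_j$ is not flat at $z_0$. Suppose that $j\le0$. The component of weight $j+1$ of \eqref{ode} shows that $N_1w_j$ and $N_2w_j$ are flat. So $j=0$, and the Taylor coefficients of $w_0$ lie in the space $V^H$ of $H$-fixed vectors.

Put $N=N_1-N_2$ and $B(z)=\kappa(\sigma_1)B_1-\kappa(\sigma_2)B_2$. Up to a flat error,
\[
(\partial_1-\partial_2)w_0=Nw_{-1}-B(z)w_0 .
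\]
Let $u\in V^H$ be a nonzero Taylor coefficient of $w_0$ of lowest order. Comparing coefficients gives $B(z_0)u\in NV+V^H$.

Write $\mathfrak{sl}_4=\mathfrak h\oplus\mathfrak r$, where $\mathfrak r$ is the space of traceless $Q$-symmetric matrices. It is an irreducible $H$-module and contains $B(z_0)$. The $H$-equivariant map $\mathfrak r\to V$, $Y\mapsto Yu$, is nonzero because $u$ is not fixed by $G$. It therefore has an equivariant left inverse, which annihilates $V^H$. Applying this inverse, we find that $B(z_0)=[N,Y]$ for some $Y\in\mathfrak r$.

The vector $e=(0,1,-1,0)$ satisfies $Ne=0$, and $N$ is $Q$-antisymmetric. Hence $Q([N,Y]e,e)=0$. On the other hand $Q(B(z_0)e,e)=-\kappa(\sigma_1)-\kappa(\sigma_2)\ne0$. This contradiction proves the first assertion.

By compactness of $I^2$ and of the unit sphere of $V$, there is $l$ such that some derivative of $\pi_+Mv$ of order at most $l$ has norm at least $c|v|$ at $z_0$. Taylor's formula gives \eqref{finitetype}.
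\end{proof}

\begin{lem}\label{avoid}
Let $V$ be a nontrivial irreducible representation of $G$, $V_\Z\subset V$ a lattice, $V'\subsetneq V$ a subspace, and $R\ge1$. There are $c,C$ such that, whenever $1/T\le\eta\le1$, the set of $z\in I^2$ for which some nonzero $w\in g_TM(z)V_\Z$ satisfies
\[
|w|\le R,\qquad\dist(w,V')\le\eta
\]
has measure at most $C\eta^c$.
\end{lem}

\begin{proof}
We may assume that $T$ is large and that $V'$ is a hyperplane. Let $d=\dim V$ and $\e=\eta^{1/(2d)}$. Let $A$ act by $\e$ on $V'$ and by $\e^{1-d}$ on the orthogonal line. Then $\det A=1$, and a vector $w$ as in the statement has $|Aw|\le(R+1)\e$.

Let $0<k<d$. Since $V$ is irreducible, no nonzero decomposable vector ${\bf v}\in\bigwedge^kV$ is fixed by $G$. By compactness, its component in the invariant complement of the fixed vectors has norm at least $c|{\bf v}|$. Choose $l$ so that \eqref{finitetype} holds for all these complements. On a disk $B$ of radius $T^{-1/(2l)}$ centered in $I^2$, we get
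\[
\sup_{z\in B}|Ag_TM(z){\bf v}|\ge c\,\e^d\,T\,T^{-1/2}|{\bf v}|\ge c|{\bf v}|.
\]
For $k=d$ the resulting inequality is trivial.

Let $P(z)$ be a Taylor polynomial, at the center of $B$, of the matrix of $M(z)$ on $V$. The norms of $(Ag_T)^{\pm1}$ are at most $T^C$. So for a sufficiently large fixed degree,
\[
Ag_TP(z)=({\rm Id}+O(1/T))\,Ag_TM(z)\quad\mbox{on }3^dB .
\]
The theorem of Kleinbock and Margulis (A2), applied to $Ag_TP$, shows that our set meets $B$ in measure at most $C\e^c|B|$. Now sum over a cover of $I^2$ by such disks with bounded overlap.
\end{proof}

Let $\Gamma\subset SL_4(\Z)$ be the principal congruence subgroup of level $4$. It preserves $\cZ\times\cZ$. Let $dg$ be the invariant probability measure on $G/\Gamma$.

\begin{prop}\label{equi}
If $\Theta$ is bounded and continuous on $I^2\times G/\Gamma$, then
\[
\lim_{T\to\infty}\int_{I^2}\Theta(z,g_TM(z)\Gamma)\,dz=\int_{I^2}\int_{G/\Gamma}\Theta\,dg\,dz .
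\]
\end{prop}

\begin{proof}
Let $\psi$ be a continuous probability density supported in the interior of $I^2$. It suffices to show that the image of $\psi\,dz$ under $z\mapsto g_TM(z)\Gamma$ tends to $dg$. Let $m$ be a limit point of these images. By Mahler's criterion and Lemma \ref{avoid} with $V=\R^4$ and $V'=0$, it is a probability measure. By \eqref{local} it is $U$-invariant.

Suppose that $m\ne dg$. By Ratner's theorem (A3), there is a proper $\Q$-subgroup $L$ such that $\{g\Gamma:g^{-1}Ug\subset L\}$ has positive measure. A rational generator of the top exterior power of ${\rm Lie}(L)$ is a vector in $\bigwedge^{\dim L}\mathfrak{sl}_4$. It is fixed by the unipotent elements of $L$, but not by the simple group $G$. Project it to a suitable nontrivial irreducible constituent $V$, defined over $\Q$, and scale it into a $\Gamma$-stable lattice $V_\Z$. We find that, for some $R$, the set of $g\Gamma$ for which $gV_\Z$ contains a nonzero vector of $V^U$ of norm less than $R$ has positive measure.

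This set lies in the open set where $gV_\Z$ contains a vector $w\neq0$ with $|w|<R$ and $\dist(w,V^U)<\eta$. By Lemma \ref{avoid}, the open set has $m$-measure at most $C\eta^c$. Letting $\eta\to0$ gives a contradiction.
\end{proof}

\section{Excursions to infinity}\label{sec:cusp}

Functions that count lattice points are unbounded on $G/\Gamma$, so Proposition \ref{equi} must be supplemented by a moment bound. Let $W_0=\{(x,x):x\in\R^2\}$ be the diagonal plane.

\begin{prop}\label{moment}
There is $s>1$ such that, for each $R_0$, the functions
\[
\cN_T(z)=\#\{v\in\Z^4\setminus W_0:\ |g_TM(z)v|\le R_0\},\qquad T\ge1,
\]
are bounded in $L^s(I^2)$.
\end{prop}

By a {\em rational $k$-vector} we mean the exterior product of a basis of $W\cap\Z^4$, where $W$ is a rational subspace of dimension $k$. It is defined up to sign. Let $v_0$ be the one belonging to $W_0$. For $k=1,2,3$, the weights of $\bigwedge^k\R^4$ are $1,0,-1$. The next lemma is where we use the monotonicity of $\kappa$.

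\begin{lem}\label{tube}
For all rational $2$-vectors $v\ne\pm v_0$ and all $\e>0$, the set
\[
Y=\{z\in I^2:\ |\pi_{\ge0}M(z)v|\le\e\}
\]
has measure at most $C\e^{4/3}$.
\end{lem}

\begin{proof}
We may take $\e$ small. It is enough to estimate the part of $Y$ in a neighborhood of fixed size of a point $z_0=(\sigma_1^0,\sigma_2^0)\in Y$. Let $W$ be the plane of $v$, and put $\e'=\e/|v|\le\e$.

A $2$-vector of weight $-1$ has the form $(0,0,0,1)\wedge(0,\xi_1,\xi_2,0)$. Therefore $\cF(z_0)W$ is within $C\e'$, in the Grassmannian, of a plane
\[
p=0,\qquad b_2=\xi b_1,\qquad\mbox{with }|\xi|\le1,
\]
after exchanging the indices $1$ and $2$ if necessary. Put $d=|1-\xi|+|\sigma_1^0-\sigma_2^0|$. When $d=0$ this plane is $\cF(z_0)W_0$, so in general $\dist(W,W_0)\le C(d+\e')$. But $v$ and $v_0$ are nonparallel integer vectors, so $\dist(W,W_0)\ge c/|v|$. Since $\e$ is small, $d\ge c/|v|$.

In the frame $(\gamma(\sigma),\dot\gamma(\sigma))$, the curve $\gamma$ is locally a graph $a=\varphi_\sigma(b)$. By \eqref{arc},
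\[
\varphi_\sigma(b)=1+\tfrac12b^2-\tfrac13\kappa(\sigma)b^3+O(b^4).
\]
For $z\in Y$, the vector $(\gamma(\sigma_1),\gamma(\sigma_2))=\cF(z)^{-1}(0,0,0,1)$ is within $C\e'$ of $W$. Its components $(b_1,b_2)$ in the frame at $z_0$ serve as local coordinates for $z$. In these coordinates
\[
|b_2-\xi b_1|\le C\e',\quad|\psi(b_1)|\le C\e',\qquad\mbox{where }\psi(b)=\varphi_{\sigma_1^0}(b)-\varphi_{\sigma_2^0}(\xi b).
\]
Now $\|\psi\|_{C^4}\le Cd$, while
\[
|\psi''(0)|+|\psi'''(0)|=(1-\xi^2)+2|\kappa(\sigma_1^0)-\xi^3\kappa(\sigma_2^0)|\ge cd .
\]
The last inequality follows from $\kappa>0$ when $\xi\le0$, and from $\dot\kappa<0$ when $\xi\ge0$. The sublevel estimate of (A5), applied to $\psi/d$ on a fixed interval about $0$, bounds the measure by $C\e'(\e'/d)^{1/3}\le C\e^{4/3}$.
\end{proof}

Write $|v|_{j,z}=|g_{2^j}M(z)v|$. Divide $I^2$ into $4^j$ equal squares, called {\em $j$-squares}. By \eqref{rescaled}, if $z$ and $z'$ lie in the same $j$-square then
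\begin{equation}\label{comparable}
|v|_{j,z}\asymp|v|_{j,z'}\asymp|v|_{j+1,z'},
\end{equation}
uniformly in $j$ and $v$. As $H$-modules, $\bigwedge^3\R^4\cong\R^4$ and $\bigwedge^2\R^4=V_1\oplus V_2$, where $V_1$ and $V_2$ are the adjoint representations of the two factors of $\mathfrak h$. For a nonzero $2$-vector $v$ put
\[
\delta(v,j,z)=2^{-j}+\dist\big(g_{2^j}M(z)v/|v|_{j,z},\ V_1\cup V_2\big).
\]

\begin{lem}\label{shrink}
There is $j_0$ with the following property. Let $j_0\le j\le n$, let $S$ be a $j$-square, $z_0\in S$, and $v$ a rational $k$-vector. Let $P(\e)$ be the proportion of $z\in S$ for which $|v|_{n,z}\le\e|v|_{j,z_0}$.

\noindent
a) $P(\e)\le C2^{-c(n-j)}\e^{s_k}$, where $s_1=s_3=1.6$ and $s_2=0.9$.

\noindent
b) If $k=2$, $v\ne\pm v_0$ and $|v|_{j,z_0}\le1$, then for $0<\theta<\frac12$,
\[
P(\e)\le C\,\delta(v,j,z_0)^{-4\theta}\,2^{-\theta(n-j)/6}\,\e^{1+\theta/6}.
\]
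\end{lem}

\begin{proof}
Let $w(r)=g_{2^j}M(z_0+2^{-j}r)v/|v|_{j,z_0}$, with $r$ in a square of fixed size. Then $|w|\asymp1$, and $w=\exp(r\cdot N)w(0)+O(2^{-j})$ in $C^3$. On the set measured by $P(\e)$ we have $|w_1|\le2^{j-n}\e$ and $|w_0|\le\e$.

None of our $H$-modules has a trivial constituent. So $\pi_+\exp(r\cdot N)w(0)$ is a polynomial of degree at most two with some coefficient of norm at least $c$. For $j\ge j_0$, the sublevel estimate (A5) gives
\begin{equation}\label{P1}
P(\e)\le C(2^{j-n}\e)^{1/2}.
\end{equation}

The remaining bounds are trivial unless $\e$ is small. At a point of our set, $|w_{-1}|\asymp1$, and by \eqref{rescaled}
\begin{equation}\label{dw}
\partial_iw_0=N_iw_{-1}+O(\e).
\end{equation}
For $k=1,3$, the formulas for $N_i$ show that $dw_0$ has a bounded inverse at such a point. For $k=2$, the singular values of $r\mapsto(r\cdot N)w_{-1}$ are comparable to the norms of the components of $w_{-1}$ in $V_1$ and $V_2$, and at least one of these is bounded below. Since $w$ is bounded in $C^2$, a cover of our set by boundedly many small disks gives
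\begin{equation}\label{P2}
P(\e)\le C\e^2\quad(k=1,3),\qquad P(\e)\le C\e\quad(k=2).
\end{equation}
Part (a) is a weighted geometric mean of \eqref{P1} and \eqref{P2}.

Under the hypotheses of (b), write $\delta=\delta(v,j,z_0)$. We claim that
\begin{equation}\label{P3}
P(\e)\le C\delta^{-4}\e^{4/3}.
\end{equation}
We may assume that $\e/\delta$ is small. Suppose first that $\delta\ge C_12^{-j}$, with $C_1$ a large constant. Then both components of $w(r)$ have norm at least $c\delta$ for all $r$. By \eqref{dw}, $\|(dw_0)^{-1}\|\le C/\delta$ at each point of our set. On the disk of radius $c\delta$ about such a point, $|w_0(r)-w_0(r')|\ge c\delta|r-r'|$. So our set is covered by $O(\delta^{-2})$ sets of diameter $O(\e/\delta)$, and $P(\e)\le C\delta^{-4}\e^2$.

Suppose next that $\delta<C_12^{-j}$. Since $|v|_{j,z_0}\le1$, we have $|\pi_{\ge0}M(z)v|\le\e$ on our set. Lemma \ref{tube} gives $P(\e)\le C4^j\e^{4/3}\le C\delta^{-2}\e^{4/3}$. This proves \eqref{P3}.

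Part (b) is the geometric mean of \eqref{P1}, \eqref{P2} and \eqref{P3} with weights $\theta/3$, $1-4\theta/3$ and $\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{moment}]
After enlarging $R_0$ we may take $T=2^n$ with $n\ge j_0$. Let $\alpha_k(j,z)$ be the maximum of $1/|v|_{j,z}$ over rational $k$-vectors. Let $\alpha_2^*$ be the maximum over rational $2$-vectors other than $\pm v_0$. Consider the span of all $v\in\Z^4$ with $|v|_{n,z}\le R_0$. If it is $W_0$, then $\cN_T(z)=0$. So in every case (A5) gives
\begin{equation}\label{lipschitz}
\cN_T(z)\le C(1+\alpha_1+\alpha_2^*+\alpha_3)(n,z).
\end{equation}

Put $\ta_1=\ta_3=\alpha_2^{1/2}$ and $\ta_2=1+\alpha_1+\alpha_3$. By the covolume inequality of (A5), rational $k$-vectors $v\neq\pm v'$ satisfy
\[
|v|_{j,z}\,|v'|_{j,z}\ge\ta_k(j,z)^{-2}.
\]
Fix $k$. Say that $v$ {\em dominates} the $j$-square $S$ if $|v|_{j,z}\,\ta_k(j,z)<1$ for all $z\in S$. A square has at most one dominating vector $v_S$, up to sign. For $j\ge j_0$, call $S$ an {\em entry square} if $v_S$ exists and either $j=j_0$ or $v_S$ does not dominate the $(j-1)$-square containing $S$. On an entry square,
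\begin{equation}\label{entry}
c\le|v_S|_{j,z}\,\ta_k(j,z)<1\qquad(z\in S).
\end{equation}
The lower bound follows from \eqref{comparable} if $j>j_0$, and from compactness if $j=j_0$.

Suppose that $|v|_{n,z}\le1/R$. If $v$ does not dominate the $n$-square containing $z$, then $\ta_k(n,z)\ge cR$. If it does, we pass to larger and larger squares and find that $v=v_S$ for an entry square $S\ni z$. Apply Lemma \ref{shrink}(a) and \eqref{entry} to each entry square, average over $z_0\in S$, and add. Together with Chebyshev's inequality for the first alternative, this gives
\begin{equation}\label{tail}
|\{z:\alpha_k(n,z)\ge R\}|\le CR^{-s_k}\sum_{j=j_0}^n2^{-c(n-j)}\int_{I^2}\ta_k(j,z)^{s_k}\,dz .
\end{equation}

Let $A_n=\max_{j_0\le j\le n}\int\ta_2(j,z)^{3/2}dz$, which is finite. By \eqref{tail} with $k=2$ and H\"older's inequality,
\[
\int\alpha_2(j,z)^{0.8}\,dz\le C(1+A_n^{0.6})\qquad(j_0\le j\le n).
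\]
Since $\ta_1^{1.6}=\ta_3^{1.6}=\alpha_2^{0.8}$, the cases $k=1,3$ of \eqref{tail} now give $A_n\le C(1+A_n^{0.6})$. Therefore
\begin{equation}\label{alpha13}
\sup_{j\ge j_0}\int_{I^2}(1+\alpha_1+\alpha_3)(j,z)^{3/2}\,dz<\infty .
\end{equation}

It remains to treat $\alpha_2^*$. Take $k=2$. Let $\delta_j(z)=\delta(v_S,j,z)$ if $z$ lies in an entry $j$-square $S$, and let $\delta_j(z)=1$ otherwise. By \eqref{entry}, $|v_S|_{j,z}<1$. Lemma \ref{avoid}, with $V=\bigwedge^2\R^4$ and $V'=V_1$ or $V_2$, gives
\[
|\{z:\delta_j(z)\le\eta\}|\le C\eta^c
\]
for $\eta\ge2^{-j}$. For smaller $\eta$ the set is empty. So a fixed small power of $1/\delta_j$ has bounded integral.

Repeat the proof of \eqref{tail}, keeping only the entry squares with $v_S\ne\pm v_0$ and using Lemma \ref{shrink}(b). The result is
\[
|\{z:\alpha_2^*(n,z)\ge R\}|\le CR^{-1-\theta/6}\sum_{j=j_0}^n2^{-\theta(n-j)/6}\int_{I^2}\ta_2(j,z)^{1+\theta/6}\,\delta_j(z)^{-4\theta}\,dz .
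\]
For small fixed $\theta$ the integrals are bounded, by \eqref{alpha13} and H\"older's inequality. Hence $\alpha_2^*(n,\cdot)$ is bounded in $L^s$ for $1<s<1+\theta/6$. The proposition follows from \eqref{lipschitz} and \eqref{alpha13}.
\end{proof}

\section{Counting pairs}\label{sec:count}

Write points of the cone over $\gamma$ as $x=F(x)\gamma(\sigma(x))$. For a pair $v=(x_1,x_2)$ of distinct points of $\cZ$ in this cone, let $z_v=(\sigma(x_1),\sigma(x_2))$. Let $m_T$ be the measure that gives mass $T^{-2}$, for each such pair, to the point
\[
(z,t,\xi)=\big(z_v,\ F(x_1)^2/T^2,\ F(x_1)^2-F(x_2)^2\big).
\]
We regard it as a measure on ${\rm int}\,I^2\times(0,\infty)\times\R$.

\begin{theo}\label{pairs}
Let $\gamma$ be a smooth arc that satisfies \eqref{arc} and meets each ray at most once.

\noindent
a) As $T\to\infty$, $m_T$ converges vaguely to $\frac14\mu(\sigma_1)\mu(\sigma_2)\,dz\,dt\,d\xi$.

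\noindent
b) Fix a compact set $\mathcal C$ and $c_0>0$. For large $T$ and every Borel set $Y\subset I^2$,
\[
m_T(\mathcal C\cap\{z\in Y\})\le C|Y_T|^c,
\]
where $Y_T$ is the $c_0/T$-neighborhood of $Y$.
\end{theo}

\begin{proof}
We have $g_T\cF(z_v)v=(p_v,0,0,q_v)$, where
\[
p_v=T(F(x_1)-F(x_2)),\qquad q_v=\frac{F(x_1)+F(x_2)}{2T}.
\]
Thus $\xi=2p_vq_v$, and $t=q_v^2+o(1)$ on compact sets. By \eqref{local}, a pair counted in (b) has $|g_TM(z)v|\le C$ whenever $|z-z_v|\le c_0/T$. Also $4v\in\Z^4\setminus W_0$. The mass in (b) is therefore at most $C\int_{Y_T\cap I^2}\cN_T$. Part (b) follows from Proposition \ref{moment} and H\"older's inequality.

For (a), note that
\[
(p,q,r)\mapsto\exp(r\cdot N)(p,0,0,q)=\big(p+\tfrac q2(r_1^2-r_2^2),\,-qr_1,\,-qr_2,\,q\big)
\]
is a diffeomorphism from $\R\times(0,\infty)\times\R^2$ onto the half-space $q>0$, with Jacobian $q^2$. Take nonnegative continuous functions $f(p,q)$, $\chi(r)$ and $\psi(z)$, with compact supports in $\R\times(0,\infty)$, $\R^2$ and ${\rm int}\,I^2$, and with $\int\chi=1$. Let $\tilde f\in C_c(\R^4)$ correspond to $f(p,q)\chi(r)$ under the diffeomorphism, and put
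\[
\Theta_T(z)=\sum_{v\in\cZ^2\setminus W_0}\tilde f(g_T\cF(z)v).
\]

A nonzero term has $a_i\asymp T$ and $b_i=O(1)$. For $z\in{\rm supp}\,\psi$ and large $T$, this forces $x_1,x_2$ to lie in the cone, $|z-z_v|\le C/T$, and $(p_v,q_v)$ to lie in a fixed compact subset of $\R\times(0,\infty)$. By (b) there are $O(T^2)$ such pairs. In each term substitute $z=z_v+r/T$ and use \eqref{local}. This gives
\begin{equation}\label{unfold}
\int\psi\,\Theta_T\,dz=T^{-2}\sum_v\psi(z_v)f(p_v,q_v)+o(1).
\end{equation}

Outside the strip $|\sigma_1-\sigma_2|\le C/T$, the vectors of $W_0$ may be restored to the sum without changing it. So outside this strip $\Theta_T(z)=\Theta(z,g_TM(z)\Gamma)$, where $\Theta$ is the continuous function
\[
\Theta(z,g\Gamma)=\sum_{v\in\cZ^2}\tilde f\big((\mu(\sigma_1)\mu(\sigma_2))^{-1/4}gv\big).
\]
By Proposition \ref{equi}, $\int\psi\min(\Theta_T,R)\,dz\to\iint\psi\min(\Theta,R)\,dg\,dz$ for each $R$. The functions $\Theta_T\le C\cN_T$ are uniformly integrable by Proposition \ref{moment}, so we may let $R\to\infty$. Siegel's formula (A4) then shows that \eqref{unfold} converges to
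\[
\int\psi(z)\mu(\sigma_1)\mu(\sigma_2)\,dz\ \iint f(p,q)\,q^2\,dp\,dq .
\]
Since $dt\,d\xi=4q^2\,dp\,dq$, this is (a).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Regard $K$ as a set of values of $\sigma$, and let $K_\eta$ be its closed $\eta$-neighborhood. This is a finite union of intervals, and $|K_{2\eta}\setminus K|\to0$ as $\eta\to0$. All large points of $\cR$ lie in the cone over $K_\eta$. Call a point of $\cZ$ in that cone {\em extra} if it is not in $\cR$. An extra point satisfies
\begin{equation}\label{extra}
\dist(\sigma(x),K)\ge c/F(x).
\end{equation}

The number of points of $\cZ$ over $K_\eta$ with $F\le T$ is asymptotic to $\frac12T^2\int_{K_\eta}\mu\,d\sigma$. By \eqref{extra}, a disk of small fixed radius about a large extra point lies in the cone over $K_{2\eta}\setminus K$. So there are at most $CT^2|K_{2\eta}\setminus K|+O_\eta(1)$ extra points with $F\le T$. Letting $T\to\infty$ and then $\eta\to0$, we obtain
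\[
\#\{x\in\cR:\nu_x\le T^2\}\sim DT^2 .
\]
By Weyl's law the doublets form the fraction $2D\cdot4\pi/|\Omega|=\rho$ of the spectrum. This completes part (b).

For part (c), we count pairs $x_1\ne x_2$ in $\cR$ with $\nu_{x_1}\le T^2$ and $a\le\nu_{x_1}-\nu_{x_2}\le b$. By Theorem \ref{pairs}, applied on dyadic scales, those with $F(x_1)\le\e T$ number $O(\e^2T^2)+O(1)$. For the others,
\[
\nu_{x_1}-\nu_{x_2}=\xi+h(\gamma(\sigma_1))-h(\gamma(\sigma_2))+o(1).
\]
Consider the compact set
\[
z\in K_\eta^2,\qquad\e^2\le t\le1,\qquad a\le\xi+h(\gamma(\sigma_1))-h(\gamma(\sigma_2))\le b .
\]
Its boundary has measure zero, so the $o(1)$ errors are harmless. By Theorem \ref{pairs}(a), its $m_T$-measure tends to
\[
(1-\e^2)(b-a)\Big(\frac12\int_{K_\eta}\mu\,d\sigma\Big)^2 .
\]

We must discard the pairs that contain an extra point. By \eqref{extra}, if $c_0$ is small and $T$ is large, the $c_0/T$-neighborhood of the set of their $z_v$ lies in $K_{2\eta}^2\setminus K^2$. By Theorem \ref{pairs}(b) their mass is at most $C|K_{2\eta}^2\setminus K^2|^c$, with $C$ independent of $\eta$. Let $T\to\infty$, then $\eta\to0$, then $\e\to0$. The count is asymptotic to $D^2(b-a)T^2$, which is \eqref{ppc}.
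\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $d=|\Omega|/4\pi$, so that $N\sim d\lambda_N$. Each ordered pair of doublets gives four ordered pairs of eigenvalues, whose differences agree up to $o(1)$. By Theorem \ref{main}, the count in the corollary is at least
\[
(1+o(1))\,4D^2\,\frac{b-a}d\,\lambda_N=(1+o(1))\,\rho^2(b-a)N.\qedhere
\]
\end{proof}

\section{The Friedlander model and the wave trace}\label{sec:friedl}

Theorem \ref{pairs} applies directly to the model of \cite{CGJ}.

\begin{prop}
In every sector $0<c_1\le n/m\le c_2$ with $c_1<c_2$, the eigenvalues \eqref{friedl} have Poisson pair correlation.
\end{prop}

\begin{proof}
Let $\zeta=\frac{3\pi}2(m-\frac14)$. By \cite[10.4.94, 10.4.105]{AS},
\[
t_m=\zeta^{2/3}+\tfrac5{48}\zeta^{-4/3}+O(\zeta^{-10/3}).
\]
So with $x=(m-\frac14,n)$ the eigenvalues are $F(x)^2+h(x)+o(1)$, where $F^2=n^2+n^{4/3}\zeta^{2/3}$ and $h=\frac5{48}(n/\zeta)^{4/3}$. The curve $F=1$ is
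\[
\gamma(u)=(1+u^2)^{-1/2}\Big(\frac{2u^3}{3\pi},1\Big),\qquad u>0,
\]
and it satisfies
\[
\gamma''=\frac{1+2u^2}{(1+u^2)^2}\,\gamma+\frac2{u(1+u^2)}\,\gamma' .
\]
It follows that
\[
\kappa=\frac{2(1+u^2)^2}{u(1+2u^2)^{3/2}},\qquad\frac{\kappa'}\kappa=-\frac{1+5u^2}{u(1+u^2)(1+2u^2)} .
\]
Thus \eqref{arc} holds on every compact arc, and the count in Section \ref{sec:count} applies with $K$ an interval.
\end{proof}

Finally we restate Theorem \ref{main}(c) in terms of the wave trace. For real $\chi\in C_c^\infty(0,\infty)$ let
\[
Z_T(t)=\sum_{x\in\cR}\chi(\sqrt{\nu_x}/T)\,e^{it\sqrt{\nu_x}} .
\]
This is the regular part of the trace at frequency $T$, with one term for each doublet. At all times comparable to $T$, its mean square is that of a sum with independent random phases.

\begin{prop}
For every oval, every admissible family and every $w\in C_c^\infty(\R\setminus\{0\})$,
\[
\int w(s)\,|Z_T(Ts)|^2\,ds=\Big(\int w\Big)\sum_{x\in\cR}\chi(\sqrt{\nu_x}/T)^2+o(T^2).
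\]
\end{prop}

\begin{proof}
The main term is the diagonal. The pair $x\ne y$ contributes the product of its two cutoffs with $\hat w(p)=\int w(s)e^{isp}ds$, where $p=T(\sqrt{\nu_x}-\sqrt{\nu_y})$. By \eqref{ppc}, the points $(p,q)=(p,\sqrt{\nu_x}/T)$, given mass $T^{-2}$, have the vague limit $4D^2q^2\,dp\,dq$. By \eqref{ppc} and Cauchy--Schwarz, the number of contributing pairs with $p$ in any unit interval is $O(T^2)$, uniformly in the interval. As $\hat w$ decays rapidly, $T^{-2}$ times the off-diagonal sum tends to a multiple of $\int\hat w=2\pi w(0)=0$.
\end{proof}

\section*{Appendix: Theorems used in the proof}

\noindent{\bf (A1) Invariant curves.}
For every oval there are $\om_1>0$ and a $C^\infty$ map $X:\R/\Z\times[0,\om_1]\to\partial\Omega$ such that each $X(\cdot,\om)$ is a positively oriented diffeomorphism, and the set of $\om$ satisfying Definition \ref{family}(ii) has positive measure in every neighborhood of $0$. This is Lazutkin's theorem \cite{L1} in the form given by Kovachev and Popov \cite{KP}; see also \cite{Pop}. Their action-angle coordinates are smooth up to the glancing circle, and the action is a smooth function of $\om^2$. The map $X$ is the projection of these coordinates to $\partial\Omega$.

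Next, fix a compact interval $J\subset(0,\frac12)$ and $\eta>0$. If $\Omega$ is close enough to the unit disk in $C^\infty$, there is a $C^\infty$ map $X:\R/\Z\times J\to\partial\Omega$, within $\eta$ of $e^{2\pi i\theta}$ in $C^4$, for which (ii) holds outside a set of $\om$ of measure less than $\eta$. This is the Whitney-smooth form of the KAM theorem for twist maps \cite{L2,Po}.

\medskip
\noindent{\bf (A2) Nondivergence} \cite[Theorem 5.2]{KM}.
Let $B\subset\R^2$ be a disk, $P:3^dB\to GL_d(\R)$ a polynomial map of degree at most $n$, and $0<\varrho\le1$. Suppose that $\sup_B|P(z){\bf v}|\ge\varrho$ for every nonzero decomposable ${\bf v}\in\bigwedge^k\Z^d$, $1\le k\le d$. Then the set of $z\in B$ for which $P(z)\Z^d$ contains a nonzero vector of norm at most $\e$ has measure at most $C(\e/\varrho)^c|B|$. The constants depend only on $d$ and $n$.

\medskip
\noindent{\bf (A3) Invariant measures} \cite{R}, \cite[Proposition 3.2]{Sh1}.
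A $U$-invariant probability measure on $G/\Gamma$ equals $dg$ if it gives mass zero to $\{g\Gamma:g^{-1}Ug\subset L\}$ for every proper algebraic subgroup $L\subset G$ defined over $\Q$.

\medskip
\noindent{\bf (A4) Siegel's formula} \cite[Section 7]{MS}.
For $f\in C_c(\R^4)$,
\[
\int_{G/\Gamma}\sum_{v\in\cZ^2}f(gv)\,dg=\int_{\R^4}f .
\]

\noindent{\bf (A5) Classical estimates.}
For a lattice in $\R^4$ and a subspace $W$ spanned by lattice vectors, let $d(W)$ be the covolume of the lattice in $W$, with $d(0)=1$. Then $d(W)d(W')\ge d(W\cap W')\,d(W+W')$. If the lattice vectors of norm at most $R_0$ span $W$, their number is at most $C(R_0)/d(W)$. See \cite[Sections 3 and 5]{EMM1}.

Suppose that $f$ is bounded in $C^{n+1}$ on an interval or a square, and that at each point some derivative of order at most $n$ has norm at least $c$. Then $\{|f|\le\e\}$ has measure at most $C\e^{1/n}$. This follows from the one-variable van der Corput lemma on small disks.

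For a fixed compact arc of nonvanishing curvature, the number of points of $\frac14\Z^2$ within $O(T^{-1/3})$ of its dilate by $T$ is $O(T^{2/3})$. This is van der Corput's lattice point bound; see \cite{Hx}.

\begin{thebibliography}{EMM2}

\bibitem[AS]{AS} M. Abramowitz and I. Stegun, {\em Handbook of Mathematical Functions}, Dover, 1972.

\bibitem[AM]{AM} K. G. Andersson and R. B. Melrose, The propagation of singularities along gliding rays, Invent. Math. 41 (1977), 197--232.

\bibitem[BR]{BR} M. V. Berry and M. Robnik, Semiclassical level spacings when regular and chaotic orbits coexist, J. Phys. A 17 (1984), 2413--2421.

\bibitem[BT]{BT} M. V. Berry and M. Tabor, Level clustering in the regular spectrum, Proc. Roy. Soc. London A 356 (1977), 375--394.

\bibitem[CdV]{CdV} Y. Colin de Verdi\`ere, Quasi-modes sur les vari\'et\'es riemanniennes, Invent. Math. 43 (1977), 15--52.

\bibitem[CGJ]{CGJ} Y. Colin de Verdi\`ere, V. Guillemin and D. Jerison, Singularities of the wave trace for the Friedlander model, arXiv:1412.7592.

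\bibitem[E]{E} N. Elkies, Rational points near curves and small nonzero $|x^3-y^2|$ via lattice reduction, Lecture Notes in Comput. Sci. 1838 (2000), 33--63.

\bibitem[EM]{EM} N. Elkies and C. McMullen, Gaps in $\sqrt n$ mod $1$ and ergodic theory, Duke Math. J. 123 (2004), 95--139.

\bibitem[EMM1]{EMM1} A. Eskin, G. Margulis and S. Mozes, Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture, Ann. of Math. 147 (1998), 93--141.

\bibitem[EMM2]{EMM2} A. Eskin, G. Margulis and S. Mozes, Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori, Ann. of Math. 161 (2005), 679--725.

\bibitem[H]{H} L. H\"ormander, {\em The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem[Hu]{Hu} J.-J. Huang, The density of rational points near hypersurfaces, Duke Math. J. 169 (2020), 2045--2077.

\bibitem[Hx]{Hx} M. N. Huxley, {\em Area, Lattice Points, and Exponential Sums}, Oxford, 1996.

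\bibitem[Ki]{Ki} W. Kim, Moments of Margulis functions and indefinite ternary quadratic forms, preprint, 2024.

\bibitem[KMW]{KMW} W. Kim, J. Marklof and M. Welsh, Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for $3$-tori, arXiv:2601.03209.

\bibitem[KM]{KM} D. Kleinbock and G. Margulis, Flows on homogeneous spaces and Diophantine approximation on manifolds, Ann. of Math. 148 (1998), 339--360.

\bibitem[KP]{KP} V. Kovachev and G. Popov, Invariant tori for the billiard ball map, Trans. Amer. Math. Soc. 317 (1990), 45--81.

\bibitem[L1]{L1} V. F. Lazutkin, Existence of caustics for the billiard problem in a convex domain, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973), 186--216.

\bibitem[L2]{L2} V. F. Lazutkin, {\em KAM Theory and Semiclassical Approximations to Eigenfunctions}, with an addendum by A. I. Shnirelman, Springer, 1993.

\bibitem[Lu]{Lu} C. Lutsko, Poissonian pair correlations for the three-particle Sutherland model, arXiv:2609.03112.

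\bibitem[Maj]{Maj} P. Major, Poisson law for the number of lattice points in a random strip with finite area, Probab. Theory Related Fields 92 (1992), 423--464.

\bibitem[Mar]{Mar} J. Marklof, Pair correlation densities of inhomogeneous quadratic forms, Ann. of Math. 158 (2003), 419--471.

\bibitem[MS]{MS} J. Marklof and A. Str\"ombergsson, The distribution of free path lengths in the periodic Lorentz gas and related lattice point problems, Ann. of Math. 172 (2010), 1949--2033.

\bibitem[Pop]{Pop} G. Popov, Invariants of the length spectrum and spectral invariants of planar convex domains, Comm. Math. Phys. 161 (1994), 335--364.

\bibitem[PT]{PT} G. Popov and P. Topalov, From KAM tori to isospectral invariants and spectral rigidity of billiard tables, arXiv:1602.03155.

\bibitem[P\"o]{Po} J. P\"oschel, Integrability of Hamiltonian systems on Cantor sets, Comm. Pure Appl. Math. 35 (1982), 653--696.

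\bibitem[R]{R} M. Ratner, On Raghunathan's measure conjecture, Ann. of Math. 134 (1991), 545--607.

\bibitem[Sa]{Sa} P. Sarnak, Values at integers of binary quadratic forms, CMS Conf. Proc. 21 (1997), 181--203.

\bibitem[Sh1]{Sh1} N. Shah, Uniformly distributed orbits of certain flows on homogeneous spaces, Math. Ann. 289 (1991), 315--334.

\bibitem[Sh2]{Sh2} N. Shah, Equidistribution of expanding translates of curves and Dirichlet's theorem on Diophantine approximation, Invent. Math. 177 (2009), 509--532.

\bibitem[Si]{Si} Ya. G. Sinai, Poisson distribution in a geometric problem, Adv. Soviet Math. 3 (1991), 199--214.

\bibitem[Sm]{Sm} A. Smith, Lattice points in thickened parabolas and rational points near hypersurfaces, arXiv:2512.00202.

\end{thebibliography}
\end{document}
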